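\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{summary}{Summary of Main Result}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
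\DeclareMathOperator{\im}{Im}

\title[The integrable structure of the NLS from the Lieb-Liniger model]{A derivation of the integrable structure of the cubic NLS from the Lieb-Liniger model on $\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons on $\R$ with a delta interaction of either sign in the mean-field regime, and we derive the integrable structure of the cubic nonlinear Schr\"odinger equation (NLS) from the Bethe ansatz for this system. The Bethe rapidities of a condensate converge to the action variables of the NLS, with macroscopic Bethe strings converging to solitons. Their power sums converge to the conserved quantities of the NLS, and the unitary group generated by each power sum converges to the corresponding flow of the NLS hierarchy. This solves a problem posed by Mendelson, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani.
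\end{abstract}

\maketitle

\section{Introduction}

The cubic nonlinear Schr\"odinger equation (NLS) on the line,
\begin{equation}\label{nls}
i\phi_t+\phi_{xx}=2\kappa|\phi|^2\phi,\qquad \kappa\in\{\pm1\},
\end{equation}
describes a Bose-Einstein condensate with a large number of particles. It is also completely integrable: it has infinitely many conserved quantities, they generate commuting flows, and they are all encoded in a scattering problem \cite{ZS,FT}. The derivation of the equation from a system of $N$ bosons is well understood. Much less is known about the microscopic origin of its integrability.

In \cite{MNPS}, Mendelson, Nahmod, Pavlovi\'c and Staffilani found infinitely many conserved quantities for the Gross-Pitaevskii (GP) hierarchy, the infinite-particle system which lies between the $N$ bosons and \eqref{nls}. Their stated long-term goal was to derive the integrable structure of the NLS from one for the $N$-particle system. With Rosenzweig, they later proved that these quantities are in involution and generate higher GP hierarchies \cite{MNPRS2}. That paper leaves open the problem of rigorously connecting the conserved quantities, and the flows which they generate, to the Lieb-Liniger model. In this work we make that connection.

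\medskip
We first describe the two structures. The conserved quantities of \eqref{nls} are $I_n(\phi)=\int\overline\phi\,w_n\,dx$, $n\ge1$, where
\begin{equation}\label{wn}
w_1=\phi,\qquad w_{n+1}=-i\partial_xw_n+\kappa\overline\phi\sum_{r=1}^{n-1}w_rw_{n-r}.
\end{equation}
To a real polynomial $P(\la)=\sum_{n=0}^d\beta_n\la^n$ we associate the functional $I_P=\sum_n\beta_nI_{n+1}$ and the equation
\begin{equation}\label{hier}
i\partial_t\phi=\nabla I_P(\phi),
\end{equation}
where $\nabla=\delta/\delta\overline\phi$. These equations form the \emph{NLS hierarchy}. The choice $P=\la^2$ gives \eqref{nls}, and $P=\la^3$ gives the complex mKdV equation $\phi_t=\phi_{xxx}-6\kappa|\phi|^2\phi_x$.

The Lieb-Liniger model \cite{LL} in the mean-field scaling is the Hamiltonian
\begin{equation}\label{LL}
H_N=-\sum_{j=1}^N\partial_{x_j}^2+2c\sum_{j<l}\delta(x_j-x_l),\qquad c=\frac\kappa N,
\end{equation}
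on $\cH_N=L^2_{\rm sym}(\R^N)$. The case $\kappa=1$ is repulsive, or defocusing, and $\kappa=-1$ is attractive, or focusing. The Bethe ansatz diagonalizes $H_N$ in terms of $N$ \emph{rapidities} $k_1,\dots,k_N$. These are real if $\kappa=1$, and are grouped into vertical \emph{strings} in $\C$ if $\kappa=-1$. One has $H_N=\sum_jk_j^2$, and the conserved charges of the model are the commuting self-adjoint operators
\begin{equation}\label{HP}
\bH_P=\sum_{j=1}^NP(k_j).
\end{equation}
In any given state the rapidities are random variables. We can now paraphrase our results, which are stated in full in \S\ref{sec:main}.

\begin{summary}
Let $\kappa=\pm1$, let $\phi\in H^\infty(\R)$ have unit $L^2$ norm, and consider the state $\phi^{\otimes N}$. The following hold as $N\to\infty$, for every real polynomial $P$.
\begin{enumerate}
\item The empirical measure of the rapidities converges in probability to the distribution of the action variables of $\phi$. The strings of length comparable to $N$ converge to the solitons contained in $\phi$.
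\item $N^{-1}\bH_P$ converges in probability to $I_P(\phi)$.
\item The reduced density matrices of $e^{-it\bH_P}\phi^{\otimes N}$ converge in trace norm to $|\phi(t)\rangle\langle\phi(t)|^{\otimes n}$, $n\ge1$, where $\phi(t)$ solves \eqref{hier} with $\phi(0)=\phi$.
\end{enumerate}
\end{summary}

The first statement holds for every condensate in $L^2$, and the other two need only finitely many derivatives. The proof does not use the integrability of the NLS. The scattering problem appears in the limit $N\to\infty$, and the involution of the $I_n$ is deduced from the commutativity of the $N$-particle charges.

The main difficulty is that the operators $\bH_P$ are very singular. They are defined only through the Bethe ansatz, and for large $n$ the normal ordered quantization of $I_n$ does not give the correct charge \cite{Gutkin,Davies}. Their expectations in $\phi^{\otimes N}$ can be infinite even for Schwartz $\phi$, see Remark \ref{rmk:infinite}. Thus there is no BBGKY hierarchy or energy estimate from which to start.

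We work instead with the exchange operators of Polychronakos \cite{Poly},
\[
\bL_j=-i\partial_{x_j}+\frac{ic}2\sum_{l\ne j}\sgn(x_j-x_l)\,s_{jl},
\]
where $s_{jl}$ interchanges $x_j$ and $x_l$. The proof rests on two observations. First, in the mean-field scaling $\bL_j$ is a self-adjoint perturbation of $-i\partial_{x_j}$ of norm at most $1/2$, uniformly in $N$. Second, on a condensate the sum over $l$ obeys a law of large numbers, and $\bL_j$ converges to a one-particle operator $L_\phi$ whose resolvent equation is the Zakharov-Shabat system. This gives the mean-field limit for the bounded charges $\sum_jf(\bL_j)$ with $f$ Schwartz. We reach the charges $\bH_P$ through a commutator estimate which is localized in the spectrum of $\bL_j$.

\subsection*{Organization of paper}
In \S\ref{sec:LL} we review earlier work and the Bethe ansatz. In \S\ref{sec:lax} we define the operators $\bL_j$ and $L_\phi$, and relate them to the rapidities and to the NLS. The main results are stated in \S\ref{sec:main}. In \S\ref{sec:bounded} we prove the results on bounded charges and scattering data. In \S\ref{sec:poly} we treat the charges $\bH_P$ and give some further applications.

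\section{On the Lieb-Liniger model}\label{sec:LL}

\subsection{History of the connection with the NLS}

The derivation of \eqref{nls} from \eqref{LL} was begun by Adami-Bardos-Golse-Teta \cite{ABGT} and carried out by Ammari-Breteaux \cite{AB}. Rosenzweig \cite{Ros} obtained a rate of convergence and treated limits of finite mass. These works concern $P=\la^2$, and they do not use the Bethe ansatz. The Hamiltonian structure of the NLS was derived from many-particle systems in \cite{MNPRS1}. The results of \cite{MNPS,MNPRS2} on the higher conserved quantities are set at $N=\infty$. To our knowledge, no flow \eqref{hier} with $\deg P\geq3$ has previously been derived from the $N$-particle system.

The correspondence between the Bethe ansatz and inverse scattering has long been expected in physics. Kulish-Manakov-Faddeev \cite{KMF} compared the quantum spectrum with the semiclassical quantization of the action variables. In the quantum inverse scattering method \cite{Skl,Thacker}, the operator with eigenvalue \eqref{ak} below is the normal ordered version of the classical coefficient $a_\phi$, which anticipates Theorem \ref{thm:scat}(i). Formal semiclassical limits of the thermodynamic Bethe ansatz appear in \cite{Bet,KCB}.

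The closest rigorous analogue that we know concerns the periodic Benjamin-Ono equation. Nazarov-Sklyanin \cite{NS} built its quantum conserved quantities from a Lax operator, and Moll \cite{Moll} proved that they concentrate at their classical values in coherent states. Our use of a spectral measure as a generating function is in the same spirit.

We borrow three further ideas. Operators of the form $\partial+q\partial^{-1}r$, such as $L_\phi$, are known Lax operators for the NLS from the theory of the constrained KP hierarchy \cite{Cheng}. We measure condensation by Pickl's counting functional \cite{Pickl,KP}. The approximation of a flow by bounded flows which commute with it is the method of Killip-Vi\c{s}an \cite{KV}, which we apply here to $N$ particles uniformly in $N$.

\subsection{The Bethe ansatz and its completeness}

Throughout, $N\ge2$, inner products are linear in the second entry, and $\|\cdot\|$ is the $L^2$ norm or the operator norm. A \emph{string of length $n$ with label $z$} is a set
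\[
\Big\{\re z+\frac iN\Big(r-\frac{n+1}2\Big):\ r=1,\dots,n\Big\},\qquad\text{where }\ \im z=\frac n{2N}.
\]
Let $\Sigma_N$ be the collection of sets $k=\{k_1,\dots,k_N\}\subset\C$ which are unions of strings with distinct real parts. When $\kappa=1$ only strings of length one are allowed. Note that $|\im k_j|\le1/2$, and that the labels of the strings of $k$ satisfy $\sum_z2\im z=1$.

The Bethe function $e_k$ is the symmetric function given for $y_1\le\dots\le y_N$ by
\begin{equation}\label{bethe}
e_k(y)=\sum_\xi\cC(\xi)e^{i\xi\cdot y},\qquad \cC(\xi)=\prod_{j<l}\Big(1-\frac{ic}{\xi_l-\xi_j}\Big),
\end{equation}
where $\xi$ runs over the $N!$ orderings of $k$. Every term of this sum is bounded in that region. Indeed, $\cC(\xi)$ vanishes unless the elements of each string occur in $\xi$ in order of increasing imaginary part, and in that case $\im\xi\cdot y\ge0$.

The only substantial result that we quote is the completeness of these functions. See \cite{Gaudin} for $\kappa=1$, and \cite{Oxford}, \cite{HO} and \cite[Theorem 2]{PS} for $\kappa=-1$.

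\begin{thm}\label{thm:planch}
There is a measure $dk$ on $\Sigma_N$ such that the transform $\widehat\Psi(k)=\int\overline{e_k}\,\Psi\,dx$, defined for $\Psi\in\cH_N\cap L^1$, extends to a unitary map from $\cH_N$ onto $L^2(\Sigma_N,dk)$. It transforms $H_N$ into multiplication by $\sum_jk_j^2$.
\end{thm}

We identify a function of $k$ with the operator on $\cH_N$ which multiplies $\widehat\Psi$ by it. This defines \eqref{HP}, which is self-adjoint because $k$ is invariant under complex conjugation. For a unit vector $\Psi$, we write $\PP$ and $\E$ for probability and expectation with respect to $|\widehat\Psi(k)|^2dk$. Finally, we set
\begin{equation}\label{ak}
a_k(\la)=\prod_{j=1}^N\frac{\la-k_j+ic/2}{\la-k_j-ic/2},\qquad \Theta_k(\la)=a_k(\la)^{-\kappa}=\prod_z\frac{\la-z}{\la-\overline z}.
\end{equation}
The last product is over the labels of the strings, and is obtained by telescoping.

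\section{Definition of the Lax operators}\label{sec:lax}

\subsection{The $N$-particle Lax operators}

\begin{defn}
On $L^2(\R^N)$, with no symmetry imposed, let
\[
B_{jl}=\frac{i\kappa}2\sgn(x_j-x_l)s_{jl},\qquad \bL_j=-i\partial_{x_j}+\frac1N\sum_{l\ne j}B_{jl}.
\]
For a bounded Borel function $f$ on $\R$, let $\bG_f=\sum_{j=1}^Nf(\bL_j)$.
\end{defn}

Since $s_{jl}$ anticommutes with $\sgn(x_j-x_l)$, the operator $B_{jl}$ is self-adjoint, and $\|B_{jl}\|=1/2$. Hence $\bL_j$ is self-adjoint on the domain of $\partial_{x_j}$. The operator $\bG_f$ commutes with permutations, so it preserves $\cH_N$.

To diagonalize $\bG_f$, define $\fm_k$ by
\begin{equation}\label{mk}
\Theta_k=\frac{1+i\fm_k/2}{1-i\fm_k/2},\qquad\text{or equivalently}\qquad a_k=\frac{1-i\kappa\fm_k/2}{1+i\kappa\fm_k/2}.
\end{equation}
As $\Theta_k$ is a finite Blaschke product, $\fm_k$ is rational, is real on $\R$, and maps the upper half-plane $\C_+$ to itself. Moreover $\fm_k(\la)\sim-1/\la$ at infinity. Therefore
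\[
\fm_k(\la)=\int\frac{d\nu_k(s)}{s-\la}
\]
for a probability measure $\nu_k$ carried by the real solutions of $\Theta_k=-1$. For real $\la$ we have $|\Theta_k(\la)-1|\le\sum_z2\im z/|\la-\overline z|$, and so
\begin{equation}\label{supp}
\operatorname{supp}\nu_k\subset\{|\la|\le1+\max_j|k_j|\}.
\end{equation}

\begin{prop}\label{prop:diag}
On $\cH_N$ we have $\bG_f=N\int f\,d\nu_k$. In particular, the restrictions of the operators $\bG_f$ to $\cH_N$ commute with each other and with every $\bH_P$.
\end{prop}

\begin{proof}
Fix $k\in\Sigma_N$ and $|\im\la|>2$. We solve $(\bL_1-\la)U=e_k$ explicitly. For an ordering $\xi$ of $k$, put
\[
v_0=\frac2{1+a_k(\la)},\qquad u_j=\frac{v_{j-1}}{\xi_j-\la+ic/2},\qquad v_j=(\xi_j-\la-ic/2)u_j,\qquad 1\le j\le N.
\]
Then $v_N=a_k(\la)v_0$, so $v_0+v_N=2$. Also $v_{j-1}-v_j=icu_j$ and $v_{j-1}+v_j=2(\xi_j-\la)u_j$. These identities and \eqref{mk} give
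\begin{equation}\label{matrix}
(\xi_j-\la)u_j+\frac{ic}2\sum_{l\neq j}\sgn(j-l)u_l=1,\qquad \frac1N\sum_ju_j=\fm_k(\la).
\end{equation}
For $x\in\R^N$ with distinct coordinates, let $y$ be its increasing rearrangement and let $j$ be the index with $x_1=y_j$. Define
\[
U(x)=U_j(y),\qquad U_j(y)=\sum_\xi\cC(\xi)u_j(\xi)e^{i\xi\cdot y}.
\]
We claim that $U$ is continuous in $x_1$. We have
\[
u_j-u_{j+1}=\frac{v_{j-1}\,(\xi_{j+1}-\xi_j+ic)}{(\xi_j-\la+ic/2)(\xi_{j+1}-\la+ic/2)}.
\]
Here $v_{j-1}$ and the denominator are unchanged when $\xi_j$ and $\xi_{j+1}$ are interchanged, while $(\xi_{j+1}-\xi_j+ic)\cC(\xi)$ changes sign. Hence $U_j=U_{j+1}$ where $y_j=y_{j+1}$, which proves the claim. Thus $U$ is bounded, and Lipschitz in $x_1$. By \eqref{matrix}, it satisfies $(\bL_1-\la)U=e_k$ almost everywhere, and its symmetrization is $N^{-1}\sum_jU_j=\fm_k(\la)e_k$.

Now let $\Psi\in\cH_N\cap L^1$ and $\Xi=(\bL_1-\overline\la)^{-1}\Psi$. The Neumann series around $(-i\partial_{x_1}-\overline\la)^{-1}$ converges in $L^1$ as well as in $L^2$, so $\Xi$ and $\partial_{x_1}\Xi$ are integrable. Integrating by parts,
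\[
\int\overline{e_k}\,\Xi=\int\overline U\,(\bL_1-\overline\la)\Xi=\int\overline U\,\Psi=\fm_k(\overline\la)\widehat\Psi(k).
\]
By Theorem \ref{thm:planch} and density, $\langle\Psi,(\bL_1-\la)^{-1}\Psi\rangle=\int\fm_k(\la)|\widehat\Psi|^2dk$ for all $\Psi\in\cH_N$ and $|\im\la|>2$. Hence the spectral measure of $\bL_1$ in $\Psi$ is $\int\nu_k|\widehat\Psi|^2dk$. Since $\langle\Psi,\bG_f\Psi\rangle=N\langle\Psi,f(\bL_1)\Psi\rangle$, the result follows by polarization.
\end{proof}

\subsection{Functional analytic toolbox}

For $f(\la)=\int e^{is\la}\hat f(s)\,ds$, let $[f]_r=\int|s|^r|\hat f(s)|\,ds$. If $T,T'$ are self-adjoint and $B$ is bounded, we define the double operator integral
\begin{equation}\label{doi}
\Gamma_f(T,T')B=i\int ds\,\hat f(s)\int_0^se^{i(s-r)T}Be^{irT'}dr,
\end{equation}
whose norm is at most $[f]_1\|B\|$. When $T-T'$ is bounded, Duhamel's formula gives
\begin{equation}\label{duh}
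f(T)-f(T')=\Gamma_f(T,T')(T-T').
\end{equation}

\begin{lem}\label{lem:loc}
Let $f,\chi$ be real Schwartz functions with $f\chi=f$. Then
\[
|\langle\Xi,(\Gamma_f(T,T')B)\Xi'\rangle|\le\|B\|\Big([f]_0[\chi]_1\|\chi(T)\Xi\|\,\|\Xi'\|+[f]_1\|\Xi\|\,\|\chi(T')\Xi'\|\Big).
\]
\end{lem}

\begin{proof}
Splitting the inner integral in \eqref{doi} gives the Leibniz rule
\[
\Gamma_{f\chi}(T,T')B=f(T)\big(\Gamma_\chi(T,T')B\big)+\big(\Gamma_f(T,T')B\big)\chi(T').
\]
It remains to note that $\|f(T)\Xi\|\le[f]_0\|\chi(T)\Xi\|$.
\end{proof}

We fix $\theta,\chi\in C_c^\infty(\R;[0,1])$ such that $\theta=1$ on $[-1,1]$, $\theta=0$ outside $(-2,2)$, $\chi=1$ on $\{1\le|\la|\le4\}$, and $\chi=0$ near the origin. For a real polynomial $f$ of degree at most $d$ and dyadic $K\ge1$, we write
\[
f^K=f\,\theta(\cdot/K),\qquad f_K=f^{2K}-f^K,\qquad \chi_K=\chi(\cdot/K).
\]
Then $f_K\chi_K=f_K$, and by scaling
\begin{equation}\label{dyadic}
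[f_K]_0+[f_K]_1\lesssim K^d,\qquad[\chi_K]_1\lesssim1,\qquad\chi_K(\la)\lesssim K^{-d-1}|\la|^{d+1}.
\end{equation}

\subsection{The limiting Lax operator}

If $W$ is a bounded operator on $L^2(\R^2)$ and $\phi\in L^2(\R)$, we define the operator $W^\phi$ on $L^2(\R)$ by $\langle u,W^\phi v\rangle=\langle u\otimes\phi,W(v\otimes\phi)\rangle$.

\begin{defn}
For $\phi\in L^2(\R)$, let $L_\phi=-i\partial_x+B_{12}^\phi$, that is,
\[
(L_\phi u)(x)=-iu'(x)+\frac{i\kappa}2\phi(x)\int\sgn(x-y)\overline{\phi(y)}u(y)\,dy.
\]
This operator is self-adjoint on $H^1(\R)$. Let $\nu_\phi$ be its spectral measure in the vector $\phi$, and put
\[
G_f(\phi)=\int f\,d\nu_\phi,\qquad\fm_\phi(\la)=\int\frac{d\nu_\phi(s)}{s-\la}.
\]
\end{defn}

We denote the moments of a measure $\nu$ by $M_r(\nu)=\int\la^rd\nu$.

\begin{lem}\label{lem:reg}
Let $n\ge1$. Then $\phi\in H^n$ if and only if $M_{2n}(\nu_\phi)<\infty$. A set is bounded in $H^n$ if and only if $\|\phi\|^2+M_{2n}(\nu_\phi)$ is bounded on it. For $r\le n$, the moment $M_r(\nu_\phi)$ is a continuous polynomial on $H^n$.
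\end{lem}

\begin{proof}
The integral in the definition of $L_\phi u$ is bounded by $\|\phi\|\|u\|$ and has derivative $2\overline\phi u$. Hence $\|B_{12}^\phi u\|_{H^r}\lesssim\|\phi\|_{H^r}^2\|u\|_{H^r}$ for all integers $r\ge0$. This shows that $\phi\mapsto L_\phi^r\phi$ is a continuous polynomial map from $H^n$ to $L^2$ for $r\le n$.

Conversely, let $M_{2n}(\nu_\phi)<\infty$ and $u_j=L_\phi^j\phi$. Then $u_j\in L^2$ for $j\le n$, and $-iu_j'=u_{j+1}-B_{12}^\phi u_j$ for $j<n$. Induction on $r$ gives $u_j\in H^r$ for $j\le n-r$, with bounds.
\end{proof}

For $\la\in\C_+$, the Zakharov-Shabat system can be written as
\begin{equation}\label{ZS}
u'=i\la u+i\phi v,\qquad v'=-i\kappa\overline\phi u.
\end{equation}
Its Jost solution is the solution with $u\in L^2$ and $v(-\infty)=1$, and $a_\phi(\la)=v(+\infty)$ is the reciprocal of the transmission coefficient. The usual form of the system \cite{FT} is obtained on multiplying $(u,v)$ by $e^{-i\la x/2}$.

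We also define real polynomials $F_n$ in the variables $M_0,\dots,M_{n-1}$ by the identity of formal series
\begin{equation}\label{Fn}
\sum_{n\ge1}F_n\la^{-n}=2\arctan\Big(\frac12\sum_{r\ge0}M_r\la^{-r-1}\Big).
\end{equation}
For example, $F_1=M_0$, $F_2=M_1$ and $F_3=M_2-M_0^3/12$. We write $F_n(\nu)$ for the value of $F_n$ at the moments of $\nu$, and $F_P=\sum_n\beta_nF_{n+1}$.

\begin{prop}\label{prop:ZS}
For $\phi\in L^2$ and $\la\in\C_+$ we have
\begin{equation}\label{aphi}
a_\phi(\la)=\frac{1-i\kappa\fm_\phi(\la)/2}{1+i\kappa\fm_\phi(\la)/2}.
\end{equation}
For $\phi\in H^n$ we have $I_n(\phi)=F_n(\nu_\phi)$.
\end{prop}

\begin{proof}
Let $u=(L_\phi-\la)^{-1}\phi$ and $v(x)=1-\frac{i\kappa}2\int\sgn(x-y)\overline\phi u\,dy$. Then $(u,v)$ solves \eqref{ZS}, and $v(\pm\infty)=1\mp i\kappa\fm_\phi(\la)/2$. Any solution with $u\in L^2$ and $v(-\infty)=0$ satisfies
\[
\|u\|_{L^2(-\infty,x)}\le(\im\la)^{-1}\|\phi\|_{L^2(-\infty,x)}^2\|u\|_{L^2(-\infty,x)},
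\]
so it vanishes near $-\infty$, and hence everywhere. Our solution has $v(-\infty)+v(+\infty)=2$, so $v(-\infty)\ne0$. It is therefore a multiple of the unique Jost solution, and \eqref{aphi} follows.

For the second claim we may assume that $\phi\in H^\infty$, by Lemma \ref{lem:reg}. Take the formal series $u=-\sum_{r\geq0}\la^{-r-1}L_\phi^r\phi$ and define $v$ as before. Then \eqref{ZS} holds formally, so $w=-u/v$ satisfies
\[
\la w=\phi-iw'+\kappa\overline\phi w^2.
\]
Comparison with \eqref{wn} gives $w=\sum_nw_n\la^{-n}$. Since $(\log v)'=i\kappa\overline\phi w$, we obtain
\[
i\kappa\sum_nI_n(\phi)\la^{-n}=\log\frac{v(+\infty)}{v(-\infty)}=-2i\kappa\arctan\frac{\fm_\phi}2,
\]
where $\fm_\phi=-\sum_rM_r(\nu_\phi)\la^{-r-1}$. This is \eqref{Fn}.
\end{proof}

Our conventions for gradients and Poisson brackets are $dF(\phi)\eta=2\re\langle\eta,\nabla F(\phi)\rangle$ and $\{F,G\}=2\im\langle\nabla F,\nabla G\rangle$. When $\phi$ is fixed, $L_j$ denotes $L_\phi$ acting in the variable $x_j$.

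\begin{lem}\label{lem:grad}
Let $f$ be a real Schwartz function. Then $G_f$ is smooth on $L^2$, and $\nabla G_f(\phi)=h_f(\phi)\phi$, where $h_f(\phi)$ is the bounded self-adjoint operator
\[
h_f(\phi)=f(L_\phi)+W_f^\phi,\qquad W_f=\Gamma_f(L_2,L_2)B_{21}.
\]
The equation $i\partial_t\phi=\nabla G_f(\phi)$ generates a smooth global flow $\Phi_f^t$ on $L^2$, which preserves the norm.
\end{lem}

\begin{proof}
Smoothness follows by iterating \eqref{duh}, which also shows that the derivatives of $G_f$ are bounded on bounded sets. The operator $W_f$ is self-adjoint, because it is the derivative of $f(L_2+\varepsilon B_{21})$ at $\varepsilon=0$. The variation of $L_\phi$ in the direction $\eta$ has matrix elements
\[
\langle\eta\otimes u,B_{21}(\phi\otimes v)\rangle+\langle\phi\otimes u,B_{21}(\eta\otimes v)\rangle.
\]
Hence, by \eqref{duh},
\begin{equation}\label{dG}
dG_f(\phi)\eta=2\re\Big(\langle\eta,f(L_\phi)\phi\rangle+\langle\eta\otimes\phi,W_f(\phi\otimes\phi)\rangle\Big).
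\end{equation}
This is the formula for the gradient. The norm is conserved because $h_f(\phi)$ is self-adjoint, so the flow is global.
\end{proof}

\section{Statement of the main results}\label{sec:main}

For a unit vector $\phi\in L^2(\R)$, let $p_j$ be the projection $|\phi\rangle\langle\phi|$ in the variable $x_j$, and let $q_j=1-p_j$. For a unit vector $\Psi\in\cH_N$ we put
\[
\alpha(\Psi,\phi)=\|q_1\Psi\|^2.
\]
This is the expected fraction of particles which are not in the state $\phi$. We say that a sequence of unit vectors $\Psi_N\in\cH_N$ \emph{condenses in $\phi$} if $\alpha(\Psi_N,\phi)\to0$. This is equivalent to the convergence in trace norm, for every $n$, of the $n$-particle reduced density matrix of $\Psi_N$ to $|\phi\rangle\langle\phi|^{\otimes n}$, see \cite{KP}. In all three theorems $\kappa$ may have either sign.

\begin{thm}\label{thm:bounded}
Let $f$ be a real Schwartz function. There is a constant $C_f$ such that, for all $N$, all $t\in\R$, and all unit vectors $\phi\in L^2(\R)$ and $\Psi\in\cH_N$,
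\[
\alpha\big(e^{-it\bG_f}\Psi,\Phi_f^t\phi\big)\le e^{C_f|t|}\Big(\alpha(\Psi,\phi)+\frac1N\Big).
\]
Moreover, $\{G_f,G_g\}=0$ on $L^2$ for all real Schwartz functions $f,g$. The flows $\Phi_f^t$ commute, and they preserve $\nu_\phi$ and $a_\phi$.
\end{thm}

Next we turn to the scattering data. For $\|\phi\|=1$, let $\Theta_\phi=a_\phi^{-\kappa}$. This function has the canonical factorization
\begin{equation}\label{fact}
\Theta_\phi(\la)=\prod_\zeta\frac{\la-\zeta}{\la-\overline\zeta}\;\exp\Big(i\int_\R\frac{d\rho_\phi(s)}{s-\la}\Big),\qquad\sum_\zeta2\im\zeta+\rho_\phi(\R)=1,
\end{equation}
which we will recover in the course of the proof. Here $\zeta$ runs over the zeros of $\Theta_\phi$ in $\C_+$, with multiplicity, and $\rho_\phi$ is a nonnegative measure. The zeros occur only if $\kappa=-1$, and they are the eigenvalues which label the solitons. The measure $\rho_\phi$ describes the radiation, and its absolutely continuous part has density $\frac\kappa\pi\log|a_\phi(s+i0)|$. Together these are the action variables of the NLS \cite{FT}. We collect them in a probability measure on $\C$,
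\[
\sigma_\phi=\rho_\phi+\sum_\zeta\big(\text{arc length on the segment }[\overline\zeta,\zeta]\big).
\]

\begin{thm}\label{thm:scat}
Let $\phi\in L^2(\R)$ be a unit vector, let $\Psi_N$ condense in $\phi$, and let $k$ be distributed according to $\Psi_N$.
\begin{enumerate}
\item[(i)] For $\la\in\C_+$ we have $\E|\Theta_k(\la)-\Theta_\phi(\la)|^2\le C_\la\big(\alpha(\Psi_N,\phi)+N^{-1}\big)$.
\item[(ii)] The measures $N^{-1}\sum_j\delta_{k_j}$ converge weakly to $\sigma_\phi$, in probability.
\item[(iii)] Let $D\subset\C_+$ be a closed disc with no zero of $\Theta_\phi$ on its boundary. With probability tending to one, the number of strings with label in $D$ equals the number of zeros of $\Theta_\phi$ in $D$.
\end{enumerate}
\end{thm}

Our main theorem concerns the charges $\bH_P$. Since a single fast particle can dominate $\bH_P$, an assumption on the large rapidities is needed.

\begin{thm}\label{main}
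Let $d\ge1$, and let $P$ be a real polynomial of degree at most $d$. Suppose that $\Psi_N$ condenses in a unit vector $\phi\in L^2(\R)$, and that the random variables
\begin{equation}\label{S}
S(k)=\frac1N\sum_{j=1}^N|k_j|^{2d+2}
\end{equation}
are tight, that is, $\lim_{A\to\infty}\limsup_{N\to\infty}\PP(S>A)=0$. Then $\phi\in H^{d+1}$, and:
\begin{enumerate}
\item[(i)] $N^{-1}\bH_P\to I_P(\phi)$ in probability.
\item[(ii)] Equation \eqref{hier} has a unique solution $\phi(\cdot)\in C(\R;L^2)\cap L^\infty_{\rm loc}(\R;H^{d+1})$ with $\phi(0)=\phi$, and for every $T<\infty$,
\[
\lim_{N\to\infty}\ \sup_{|t|\le T}\ \alpha\big(e^{-it\bH_P}\Psi_N,\phi(t)\big)=0.
\]
\end{enumerate}
The hypotheses hold for $\Psi_N=\phi^{\otimes N}$ whenever $\phi$ is a unit vector which belongs to $H^{d+1}$.
\end{thm}

\begin{rmk}\label{rmk:infinite}
Convergence in probability cannot be replaced by convergence of expectations in (i). For Schwartz $\phi$, the function $\phi^{\otimes N}$ violates the boundary condition $(\partial_{x_2}-\partial_{x_1})\Psi=c\Psi$ at $x_2=x_1+0$. So it is not in the domain of $H_N$, and $\E(\sum_jk_j^2)^2=\infty$. As the imaginary parts are bounded, it follows that $\E\sum_jk_j^4=+\infty$ for every $N\ge2$.
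\end{rmk}

\begin{rmk}
Let $\kappa=-1$ and $\phi(x)=\frac14\operatorname{sech}(x/8)$. This is the two-soliton breather of \cite{SY}, for which $a_\phi$ has zeros at $3i/8$ and $i/8$. By Theorem \ref{thm:scat}, with probability tending to one there are two strings of lengths $(\frac34+o(1))N$ and $(\frac14+o(1))N$. The quantum splitting of this breather was studied for small $N$ in \cite{YMHO}.
\end{rmk}

\section{The mean-field limit for bounded charges}\label{sec:bounded}

\subsection{Convergence of the Lax operator}

Fix a unit vector $\phi\in L^2(\R)$. For $\Xi\in L^2(\R^N)$, not necessarily symmetric, define
\[
\|\Xi\|_\phi^2=\frac1N\Big(\|\Xi\|^2+\sum_{l=1}^N\|q_l\Xi\|^2\Big).
\]
For a unit vector $\Psi\in\cH_N$ we have $\|\Psi\|_\phi^2=\alpha(\Psi,\phi)+1/N$. An operator $Y$ which acts on at most two of the variables commutes with all the other $q_l$, so
\begin{equation}\label{two}
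\|Y\Xi\|_\phi\le\sqrt3\,\|Y\|\,\|\Xi\|_\phi.
\end{equation}
The following law of large numbers is the basic estimate.

\begin{lem}\label{lem:lln}
Let $W$ be bounded on $L^2(\R^2)$. Let $W_{jl}$ denote $W$ acting in $(x_j,x_l)$, and let $W^\phi_j$ denote $W^\phi$ acting in $x_j$. Then
\[
\Big\|\Big(\frac1N\sum_{l\ne j}W_{jl}-W_j^\phi\Big)\Xi\Big\|\le5\|W\|\,\|\Xi\|_\phi.
\]
\end{lem}

\begin{proof}
Assume that $\|W\|=1$, and let $Z_l=W_{jl}-W_j^\phi$. The operator in the statement equals $N^{-1}\sum_{l\ne j}Z_l-N^{-1}W_j^\phi$, and the last term contributes at most $\|\Xi\|_\phi$. We have $\|Z_l\|\le2$ and $p_lZ_lp_l=0$, so
\[
Z_l=Z_lq_l+q_lZ_lp_l.
\]
The terms $Z_lq_l$ contribute at most $2N^{-1}\sum_l\|q_l\Xi\|\le2\|\Xi\|_\phi$. If $j,l,l'$ are distinct, then $q_{l'}$ commutes with $q_lZ_lp_l$. Therefore
\[
|\langle q_lZ_lp_l\Xi,q_{l'}Z_{l'}p_{l'}\Xi\rangle|=|\langle Z_lp_lq_{l'}\Xi,Z_{l'}p_{l'}q_l\Xi\rangle|\le4\|q_{l'}\Xi\|\,\|q_l\Xi\|,
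\]
and
\[
\Big\|\sum_{l\ne j}q_lZ_lp_l\Xi\Big\|^2\le4N\|\Xi\|^2+4\Big(\sum_l\|q_l\Xi\|\Big)^2\le4N^2\|\Xi\|_\phi^2.\qedhere
\]
\end{proof}

Taking $W=B_{12}$ gives $\|(\bL_j-L_j)\Xi\|\lesssim\|\Xi\|_\phi$. We insert this in Duhamel's formula and use \eqref{two} with $Y=e^{irL_j}$. The result is
\begin{equation}\label{laxconv}
\|(e^{is\bL_j}-e^{isL_j})\Xi\|\lesssim|s|\,\|\Xi\|_\phi,\qquad\|(g(\bL_j)-g(L_j))\Xi\|\lesssim[g]_1\|\Xi\|_\phi.
\end{equation}
Lemma \ref{lem:lln} with $W=1\otimes g(L_\phi)$ shows that $\|(N^{-1}\sum_jg(L_j)-G_g(\phi))\Xi\|\lesssim[g]_0\|\Xi\|_\phi$. Together with \eqref{laxconv} and Proposition \ref{prop:diag}, this yields, in any state $\Psi\in\cH_N$,
\begin{equation}\label{conc}
\E\Big|\int g\,d\nu_k-\int g\,d\nu_\phi\Big|^2\lesssim([g]_0+[g]_1)^2\Big(\alpha(\Psi,\phi)+\frac1N\Big).
\end{equation}

\subsection{The proof of Theorem \ref{thm:bounded}}

For $j\ge2$, let $\bL_j'=\bL_j-N^{-1}B_{j1}$. This operator does not involve $x_1$. It differs from $\bL_j$ by $O(1/N)$, so it also satisfies \eqref{laxconv}. By \eqref{duh},
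\begin{equation}\label{X}
X_f:=\bG_f-\sum_{j\ge2}f(\bL_j')=f(\bL_1)+\frac1N\sum_{j\ge2}\Gamma_f(\bL_j',\bL_j)B_{j1}.
\end{equation}
Thus $X_f$ is self-adjoint, and for every bounded operator $O_1$ acting in $x_1$ alone,
\begin{equation}\label{comm}
[\bG_f,O_1]=[X_f,O_1],\qquad\|X_f\|\le[f]_0+[f]_1.
\end{equation}

\begin{lem}\label{lem:X}
With $h_f(\phi)$ acting in $x_1$, we have $\|(X_f-h_f(\phi))\Xi\|\lesssim([f]_1+[f]_2)\|\Xi\|_\phi$.
\end{lem}

\begin{proof}
By \eqref{laxconv} we may replace $f(\bL_1)$ by $f(L_1)$ in \eqref{X}. For the other terms, write
\begin{align*}
&e^{i(s-r)\bL_j'}B_{j1}e^{ir\bL_j}-e^{i(s-r)L_j}B_{j1}e^{irL_j}\\
&\qquad=e^{i(s-r)\bL_j'}B_{j1}\big(e^{ir\bL_j}-e^{irL_j}\big)+\big(e^{i(s-r)\bL_j'}-e^{i(s-r)L_j}\big)B_{j1}e^{irL_j}.
\end{align*}
Let $r$ lie between $0$ and $s$. By \eqref{laxconv} and \eqref{two}, this operator applied to $\Xi$ has norm $\lesssim|s|\,\|\Xi\|_\phi$. Hence we may replace $\Gamma_f(\bL_j',\bL_j)B_{j1}$ by $\Gamma_f(L_j,L_j)B_{j1}=(W_f)_{1j}$, with an error $\lesssim[f]_2\|\Xi\|_\phi$. Finally we apply Lemma \ref{lem:lln} to $W_f$, whose norm is at most $[f]_1$.
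\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Let $\Psi(t)=e^{-it\bG_f}\Psi$, $\phi(t)=\Phi_f^t\phi$ and $\alpha(t)=\alpha(\Psi(t),\phi(t))$. Let $p_1,q_1$ refer to $\phi(t)$, and let $h=h_f(\phi(t))$ act in $x_1$. Then $\partial_tp_1=-i[h,p_1]$. By \eqref{comm}, Lemma \ref{lem:X} and \eqref{two},
\[
|\alpha'(t)|=|\langle\Psi(t),[X_f-h,p_1]\Psi(t)\rangle|\le2\|q_1\Psi(t)\|\,\|(X_f-h)p_1\Psi(t)\|\le C_f\Big(\alpha(t)+\frac1N\Big).
\]
Gronwall's inequality proves the first assertion.

Now take $\Psi=\phi^{\otimes N}$. By Proposition \ref{prop:diag}, the quantity $N^{-1}\langle\Psi(t),\bG_g\Psi(t)\rangle$ does not depend on $t$. By \eqref{conc} and the first assertion, it converges to $G_g(\phi(t))$ as $N\to\infty$. Hence $G_g$ is conserved by $\Phi_f^t$, and $\{G_f,G_g\}(\phi)=0$ when $\|\phi\|=1$.

To remove the normalization, let $\phi_b(x)=b\phi(bx)$ for $b>0$. The map $\phi\mapsto\phi_b$ is $\sqrt b$ times a unitary map, and this unitary map conjugates $bL_\phi$ to $L_{\phi_b}$. Therefore $G_f(\phi_b)=b\,G_{f(b\,\cdot)}(\phi)$, and the bracket vanishes on all of $L^2$. It follows that the flows preserve $\nu_\phi$, and hence $a_\phi$ by \eqref{aphi}. It also follows that the smooth Hamiltonian vector fields commute, so that $\Phi_f^t\Phi_g^s=\Phi^1_{tf+sg}$.
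\end{proof}

\subsection{The proof of Theorem \ref{thm:scat}}

By \eqref{aphi}, we have $\Theta_\phi=(1+i\fm_\phi/2)/(1-i\fm_\phi/2)$. Since $\fm_k$ and $\fm_\phi$ have positive imaginary part in $\C_+$, comparison with \eqref{mk} gives $|\Theta_k-\Theta_\phi|\le|\fm_k-\fm_\phi|$ there. The function $g(s)=(s-\la)^{-1}$ has $[g]_0=(\im\la)^{-1}$ and $[g]_1=(\im\la)^{-2}$. So (i) follows from \eqref{conc}.

Realize the random sets $k=k^{(N)}$ on one probability space. By (i), every subsequence has a further subsequence along which, almost surely, $\Theta_k\to\Theta_\phi$ on a countable dense subset of $\C_+$. The convergence is then locally uniform, because $|\Theta_k|\le1$. It suffices to prove (ii) and (iii) for a deterministic sequence with this property. Note that
\begin{equation}\label{asym}
\Theta_\phi(iy)=1-y^{-1}+o(y^{-1})\qquad\text{as }y\to\infty,
\end{equation}
so $\Theta_\phi$ is not identically zero. Statement (iii) is now Hurwitz's theorem.

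For (ii), consider the probability measures $\omega_N=\sum_z2\im z\,\delta_z$ on the strip $\{0\le\im z\le1/2\}$. For $\im\la>1$ we have
\[
\Theta_k(\la)=\exp\int\ell_\la\,d\omega_N,\qquad\ell_\la(z)=\int_{-1/2}^{1/2}\frac{i\,d\tau}{\re z+2i\tau\im z-\la}.
\]
The function $\ell_\la$ is continuous on the strip and vanishes at infinity. So every vague limit point $\omega$ of $\omega_N$ satisfies $\Theta_\phi(\la)=\exp\int\ell_\la\,d\omega$. Taking $\la=iy\to i\infty$ and using \eqref{asym}, we see that $\omega$ has mass one. By Hurwitz's theorem, the restriction of $\omega$ to $\C_+$ is $\sum_\zeta2\im\zeta\,\delta_\zeta$. Thus \eqref{fact} holds with $\rho_\phi=\omega|_\R$, first for $\im\la>1$ and then on $\C_+$ by analytic continuation. Since \eqref{fact} determines $\rho_\phi$, the limit point is unique, and $\omega_N\to\omega$ weakly.

Finally, replace each point mass $\delta_z$ by the uniform probability measure on $[\overline z,z]$. This operation is weakly continuous, and it sends $\omega$ to $\sigma_\phi$. It sends $\omega_N$ to the measure obtained from $N^{-1}\sum_j\delta_{k_j}$ by spreading each atom over a segment of length $1/N$. This proves (ii). \qed

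\section{The mean-field limit for polynomial charges}\label{sec:poly}

Throughout this section $d\ge1$ is fixed and $S$ is given by \eqref{S}. Implicit constants may depend on $d$ and on the polynomials involved, but never on $N$, $k$ or $K$.

\subsection{Moments of the rapidities}

\begin{lem}\label{lem:mom}
For $k\in\Sigma_N$, the quantities $1+S(k)$ and $1+M_{2d+2}(\nu_k)$ are comparable. If $\deg P\le d$, then
\begin{equation}\label{HF}
\Big|\sum_jP(k_j)-NF_P(\nu_k)\Big|\lesssim\frac{1+S(k)}N.
\end{equation}
\end{lem}

\begin{proof}
For large $|\la|$, formulas \eqref{ak} and \eqref{mk} give
\[
ic\sum_j\int_{-1/2}^{1/2}\frac{d\tau}{\la-k_j-ic\tau}=\log a_k(\la)=-2i\kappa\arctan\frac{\fm_k(\la)}2.
\]
Expanding in $1/\la$ and using \eqref{Fn}, we find
\begin{equation}\label{exact}
F_n(\nu_k)=\frac1N\sum_j\int_{-1/2}^{1/2}(k_j+ic\tau)^{n-1}d\tau.
\end{equation}
The terms which are odd in $\tau$ integrate to zero, and this proves \eqref{HF}.

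If $|\im w|\le1$, then $\re w^{2d+2}\ge\frac12|w|^{2d+2}-C$. So \eqref{exact} gives $S\lesssim1+|F_{2d+3}(\nu_k)|$. Every monomial $M_{r_1}\cdots M_{r_l}$ in $F_{2d+3}$ has $r_1+\dots+r_l\le2d+2$. By H\"older's inequality, it is bounded by $1+M_{2d+2}(\nu_k)$.

Conversely, inverting \eqref{Fn} writes $M_{2d+2}$ as a linear combination of monomials $F_{n_1}\cdots F_{n_l}$ with $n_1+\dots+n_l=2d+3$. By \eqref{exact} we have $|F_n(\nu_k)|\lesssim(1+S)^{(n-1)/(2d+2)}$ for $n\le2d+3$. Hence $M_{2d+2}(\nu_k)\lesssim1+S$.
\end{proof}

\begin{prop}\label{prop:tight}
If $\phi\in H^{d+1}$ and $\|\phi\|=1$, then $S$ is tight in the states $\phi^{\otimes N}$.
\end{prop}

\begin{proof}
Let $K>0$ and $g=\theta(\cdot/K)$, so that $[g]_1\lesssim1/K$. By Proposition \ref{prop:diag} and \eqref{laxconv},
\[
\E\,\nu_k(|\la|\ge2K)\le\|(1-g(\bL_1))\phi^{\otimes N}\|^2\le2\nu_\phi(|\la|\ge K)+\frac C{NK^2}.
\]
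Put $R=N^{1/(2d+2)}$, and define
\[
Y=\int\min(|\la|,R)^{2d+2}d\nu_k,\qquad Y'=N\nu_k(|\la|>R).
\]
The moment $M_{2d+2}(\nu_\phi)$ is finite by Lemma \ref{lem:reg}. So the tail bound gives
\[
\E Y\lesssim M_{2d+2}(\nu_\phi)+\frac{R^{2d}}N=O(1),\qquad\E Y'\lesssim\int_{|\la|\ge R/2}\la^{2d+2}d\nu_\phi+R^{-2}\to0.
\]
By \eqref{supp}, we have $\la^{2d+2}\lesssim N(1+S)$ on the support of $\nu_k$. Lemma \ref{lem:mom} then yields
\[
1+S\lesssim1+M_{2d+2}(\nu_k)\lesssim1+Y+(1+S)Y'.
\]
With probability tending to one, $Y'$ is so small that the last term can be absorbed on the left. On this event $S\lesssim1+Y$, which proves tightness.
\end{proof}

\subsection{The flows of the NLS hierarchy}

We next obtain the solutions of \eqref{hier} as limits of the flows of Theorem \ref{thm:bounded}. Let
\[
\cB_A=\{\phi\in L^2:\ \|\phi\|^2+M_{2d+2}(\nu_\phi)\le A\}.
\]
These sets are invariant under all the flows $\Phi_g^t$. By Lemma \ref{lem:reg} they are bounded in $H^{d+1}$, and every bounded subset of $H^{d+1}$ is contained in one of them.

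Let $f$ be a real polynomial of degree at most $d$. Applying Lemma \ref{lem:loc} to \eqref{dG} and using \eqref{dyadic}, we obtain
\[
\|\nabla G_{f_K}(\phi)\|\lesssim_AK^d\|\chi_K(L_\phi)\phi\|\lesssim_AK^{-1},\qquad\phi\in\cB_A.
\]
Hence $\nabla G_{f^K}$ converges uniformly on $\cB_A$ as $K\to\infty$. Also $G_{f^K}\to G_f$ uniformly on $\cB_A$. Integrating along segments in $H^{d+1}$ identifies the limit of the gradients, and
\begin{equation}\label{gradconv}
\|\nabla G_f-\nabla G_{f^K}\|\lesssim_AK^{-1}\qquad\text{on }\cB_A.
\end{equation}
In particular, $G_f$ and $\nabla G_f$ are continuous on $\cB_A$ in the $L^2$ topology. Moreover $\{G_f,G_g\}=0$ on $H^{d+1}$ if $g$ is a real Schwartz function or another such polynomial. For dyadic $K'>K$ we have $\Phi^t_{f^{K'}}=\Phi^t_{f^{K'}-f^K}\Phi^t_{f^K}$, and so
\begin{equation}\label{cauchy}
\|\Phi^t_{f^{K'}}\phi-\Phi^t_{f^K}\phi\|\lesssim_A|t|K^{-1},\qquad\phi\in\cB_A.
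\end{equation}

\begin{prop}\label{prop:flow}
Let $\phi\in H^{d+1}$ and $\deg P\le d$, and define
\begin{equation}\label{frozen}
f(\la)=\sum_{r=0}^d\frac{\partial F_P}{\partial M_r}(\nu_\phi)\,\la^r.
\end{equation}
Then $\phi(t)=\lim_{K\to\infty}\Phi^t_{f^K}\phi$ exists in $L^2$, locally uniformly in $t$. It is the unique solution of \eqref{hier} in $C(\R;L^2)\cap L^\infty_{\rm loc}(\R;H^{d+1})$ with $\phi(0)=\phi$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:ZS} and the chain rule, for $\psi\in H^{d+1}$,
\begin{equation}\label{chain}
\nabla I_P(\psi)=\sum_{r=0}^d\frac{\partial F_P}{\partial M_r}(\nu_\psi)\,\nabla G_{\la^r}(\psi).
\end{equation}
This equals $\nabla G_f(\psi)$ whenever $\nu_\psi=\nu_\phi$.

Choose $A$ with $\phi\in\cB_A$. The limit $\phi(t)$ exists by \eqref{cauchy}. Each $G_g$ with $g$ Schwartz is conserved by $\Phi^t_{f^K}$ and is continuous on $L^2$. So $\nu_{\phi(t)}=\nu_\phi$, and $\phi(t)\in\cB_A$. By \eqref{gradconv} we can pass to the limit in the integral form of the equation. This gives $i\partial_t\phi(t)=\nabla G_f(\phi(t))=\nabla I_P(\phi(t))$.

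Let $\psi(t)$ be another solution in the stated class. By \eqref{chain} it is $C^1$ with values in $L^2$, and $\partial_tG_g(\psi)=\{G_g,I_P\}(\psi)=0$ for all real Schwartz $g$. Thus $\nu_{\psi(t)}=\nu_\phi$ and $i\partial_t\psi=\nabla G_f(\psi)$. Put $\psi_K(t)=\Phi^{-t}_{f^K}\psi(t)\in\cB_A$. The flow $\Phi_{f^K}$ preserves each vector field $-i\nabla G_{f^{K'}}$, and therefore also their limit $-i\nabla G_f$. It follows that
\[
i\partial_t\psi_K=\nabla G_f(\psi_K)-\nabla G_{f^K}(\psi_K).
\]
By \eqref{gradconv}, $\psi_K(t)\to\phi$ as $K\to\infty$. The continuous maps $\Phi^t_{f^K}$ converge uniformly on $\cB_A$ by \eqref{cauchy}. Hence $\psi(t)=\Phi^t_{f^K}\psi_K(t)\to\phi(t)$, so $\psi(t)=\phi(t)$.
\end{proof}

\subsection{The proof of Theorem \ref{main}}

We first prove the $N$-particle counterpart of \eqref{gradconv}. Fix $A\geq1$, and let $\Pi$ be the projection of $\cH_N$ given by the indicator function of $\{S\le A\}$. By \eqref{supp}, there is a dyadic number $R\lesssim_AN^{1/(2d+2)}$ such that $\nu_k$ is supported in $[-R,R]$ whenever $S(k)\le A$. For a polynomial $f$, we define $\bG_f=N\int f\,d\nu_k$ on the range of $\Pi$. It is bounded there, and equals $\bG_{f^R}$.

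\begin{lem}\label{lem:comm}
Let $O$ be a self-adjoint operator on $L^2(\R)$ with $\|O\|\le1$, and let $\mathbf O=\Pi\big(N^{-1}\sum_jO_j\big)\Pi$. Let $f$ be a real polynomial of degree at most $d$. Then, on the range of $\Pi$,
\[
\|[\bG_f-\bG_{f^K},\mathbf O]\|\lesssim_AK^{-1}+N^{-1/2},\qquad\|[\bG_f,\mathbf O]\|\lesssim_A1.
\]
\end{lem}

\begin{proof}
Let $\Psi=\Pi\Psi$ be a unit vector. By Proposition \ref{prop:diag}, \eqref{dyadic} and Lemma \ref{lem:mom}, for each $j$ and each dyadic $K$,
\[
\|\chi_K(\bL_j)\Psi\|^2=\E\int\chi_K^2\,d\nu_k\lesssim_AK^{-2d-2}.
\]
For $j\ge2$ the operator $\bL_j'$ commutes with $O_1$. So, by \eqref{duh},
\[
\|\chi_K(\bL_j')O_1\Psi\|\le\|\chi_K(\bL_j')\Psi\|\lesssim_AK^{-d-1}+N^{-1}.
\]
We now apply Lemma \ref{lem:loc} to each term of the sum in \eqref{X}, with $\Xi=O_1\Psi$ and $\Xi'=\Psi$. For the first term of \eqref{X} we use $\|f_K(\bL_1)\Psi\|\le[f_K]_0\|\chi_K(\bL_1)\Psi\|$. By the symmetry of $\Psi$ and \eqref{comm}, we obtain
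\[
|\langle\Psi,[\bG_{f_K},\mathbf O]\Psi\rangle|\le2|\langle O_1\Psi,X_{f_K}\Psi\rangle|\lesssim_AK^{-1}+K^dN^{-1}.
\]
Since $i[\bG_{f_K},\mathbf O]$ is self-adjoint, this bounds its norm. On the range of $\Pi$, the operator $\bG_f-\bG_{f^K}$ is the sum of the $\bG_{f_{K'}}$ over dyadic $K'$ with $K\le K'<R$. As $R^d\lesssim_AN^{1/2}$, the first estimate follows. The second follows from the first with $K=1$, together with \eqref{comm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The last sentence of the theorem is Proposition \ref{prop:tight}.

By \eqref{conc}, $\int g\,d\nu_k\to\int g\,d\nu_\phi$ in probability for every Schwartz function $g$. By Lemma \ref{lem:mom}, the variables $M_{2d+2}(\nu_k)$ are tight. Taking $g=\la^{2d+2}\theta(\la/K)$ and letting $K\to\infty$ shows that $M_{2d+2}(\nu_\phi)<\infty$. So $\phi\in H^{d+1}$ by Lemma \ref{lem:reg}. Truncating the lower moments in the same way gives
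\begin{equation}\label{momconv}
M(\nu_k):=(M_r(\nu_k))_{r=0}^d\ \longrightarrow\ M^*:=(M_r(\nu_\phi))_{r=0}^d\qquad\text{in probability}.
\end{equation}
Statement (i) now follows from \eqref{HF} and Proposition \ref{prop:ZS}.

We turn to (ii). Existence and uniqueness were proved in Proposition \ref{prop:flow}. Let $f$ be given by \eqref{frozen}, and fix $A\geq1$, a dyadic $K$, and $0<\varepsilon\le1$. The idea is to linearize $F_P$ at $M^*$, and to show that the remainder has little effect on one-particle observables. Define, for $y\in\R^{d+1}$,
\[
Z(y)=\Big(F_P(y)-F_P(M^*)-dF_P(M^*)(y-M^*)\Big)\,\theta\big(|y-M^*|/\varepsilon\big).
\]
The functions $y\mapsto\varepsilon^{-2}Z(M^*+\varepsilon y)$ have a common compact support, and all their derivatives are bounded uniformly in $\varepsilon$. Hence $Z(y)=\int e^{i\xi\cdot y}\hat Z(\xi)\,d\xi$ with
\[
\int|\xi|\,|\hat Z(\xi)|\,d\xi\lesssim\varepsilon.
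\]
On the range of $\Pi$, consider the commuting bounded operators $\bM=(N^{-1}\bG_{\la^r})_{r=0}^d$. For $\mathbf O$ as in Lemma \ref{lem:comm}, we have
\[
\|[e^{i\xi\cdot\bM},\mathbf O]\|\le\|[\xi\cdot\bM,\mathbf O]\|\lesssim_A|\xi|/N.
\]
Therefore the self-adjoint operator $\Lambda=\bG_f-\bG_{f^K}+NZ(\bM)$ on the range of $\Pi$ satisfies $\|[\Lambda,\mathbf O]\|\lesssim_AK^{-1}+N^{-1/2}+\varepsilon$. It follows that
\begin{equation}\label{slow}
\|e^{it\Lambda}\mathbf Oe^{-it\Lambda}-\mathbf O\|\lesssim_A|t|\big(K^{-1}+N^{-1/2}+\varepsilon\big).
\end{equation}

Let $\Omega=\{S\le A,\ |M(\nu_k)-M^*|\le\varepsilon\}$. By \eqref{HF} and the definitions of $f$ and $Z$, there is a real constant $b_N$ such that, as functions of $k$,
\[
\bH_P=b_N+\Lambda+\bG_{f^K}+O_A(1/N)\qquad\text{on }\Omega.
\]
All of these operators are multiplication operators in $k$. Hence
\begin{equation}\label{norm}
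\big\|e^{-it\bH_P}\Psi_N-e^{-itb_N}e^{-it\Lambda}\,\Pi e^{-it\bG_{f^K}}\Psi_N\big\|\le2\PP(\Omega^c)^{1/2}+C_A|t|/N.
\end{equation}
Also $\|(1-\Pi)e^{-it\bG_{f^K}}\Psi_N\|^2\le\PP(\Omega^c)$.

For fixed $t$, put $\phi_K(t)=\Phi^t_{f^K}\phi$ and take $O=1-|\phi_K(t)\rangle\langle\phi_K(t)|$. The expectation of $N^{-1}\sum_jO_j$ in a state $\Psi$ is $\alpha(\Psi,\phi_K(t))$, and this differs from $\alpha(\Psi,\phi(t))$ by at most $2\|\phi_K(t)-\phi(t)\|$. So \eqref{slow} and \eqref{norm} give
\begin{align*}
\alpha\big(e^{-it\bH_P}\Psi_N,\phi(t)\big)&\le\alpha\big(e^{-it\bG_{f^K}}\Psi_N,\phi_K(t)\big)+2\|\phi_K(t)-\phi(t)\|\\
&\qquad+C\,\PP(\Omega^c)^{1/2}+C_A|t|\big(K^{-1}+N^{-1/2}+\varepsilon\big),
\end{align*}
where $C$ is an absolute constant. We take the supremum over $|t|\le T$ and let $N\to\infty$. The first term on the right tends to zero by Theorem \ref{thm:bounded}, and $\limsup_N\PP(\Omega^c)\le\limsup_N\PP(S>A)$ by \eqref{momconv}. Next we let $\varepsilon\to0$ and $K\to\infty$, using Proposition \ref{prop:flow}. We arrive at
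\[
\limsup_{N\to\infty}\ \sup_{|t|\le T}\ \alpha\big(e^{-it\bH_P}\Psi_N,\phi(t)\big)\le C\limsup_{N\to\infty}\PP(S>A)^{1/2}.
\]
The right side tends to zero as $A\to\infty$, which completes the proof.
\end{proof}

\subsection{Further applications}

The first consequence is classical. We record it because it has now been deduced from the commutativity of the $N$-particle charges.

\begin{cor}
On $H^\infty(\R)$ we have $\{I_n,I_m\}=0$ for all $n,m$, and $a_\phi$ is conserved by every flow \eqref{hier}.
\end{cor}

\begin{proof}
The first claim follows from \eqref{chain} and $\{G_{\la^r},G_{\la^{r'}}\}=0$. The second follows from \eqref{aphi} and the conservation of $\nu_\phi$ in Proposition \ref{prop:flow}.
\end{proof}

Finally, we return to the GP hierarchy. The smooth admissible data considered in \cite{MNPS} have the form
\begin{equation}\label{deF}
\gamma^{(n)}=\int|\phi\rangle\langle\phi|^{\otimes n}\,d\mu(\phi),\qquad n\ge1,
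\end{equation}
where the probability measure $\mu$ is concentrated on the smooth unit vectors $\{\phi\in H^\infty:\|\phi\|=1\}$. The conserved quantities of that paper are $\Tr\mathbf W_n^1\gamma^{(n)}=\int I_n\,d\mu$.

\begin{cor}
Let $\gamma^{(n)}$ be given by \eqref{deF}, and take $\gamma^{(N)}$ as the state of the $N$-particle system. Then the law of $N^{-1}\sum_jk_j^{n-1}$ converges weakly to the law of $I_n$ under $\mu$, whose mean is $\Tr\mathbf W_n^1\gamma^{(n)}$. For every real polynomial $P$, every $n$ and every $t$,
\[
\Tr_{n+1,\dots,N}\big(e^{-it\bH_P}\gamma^{(N)}e^{it\bH_P}\big)\longrightarrow\int|\phi(t)\rangle\langle\phi(t)|^{\otimes n}\,d\mu(\phi)
\]
in trace norm, where $\phi(t)$ solves \eqref{hier} with $\phi(0)=\phi$.
\end{cor}

\begin{proof}
The law of $k$ and the evolved state are both linear in the initial state. We apply Theorem \ref{main} to each $\phi^{\otimes N}$ and use dominated convergence.
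\end{proof}

\begin{rmk}
The limits in this corollary are superpositions of the factorized solutions of the higher GP hierarchies of \cite{MNPRS2}. We have not addressed the optimal regularity or the rate of convergence in Theorem \ref{main}, nor the corresponding problem on the circle.
\end{rmk}

\end{document}
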